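\documentclass{article}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}

\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}

\title{The Maximal Slope of Steady Water Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We determine which maximal slopes occur for Stokes waves of any depth and for solitary waves, a problem that goes back to Krasovskii. Let \(\beta_{*}\) be the largest inclination of the almost-highest wave of Longuet-Higgins and Fox. For every relative depth there is exactly one wave of maximal inclination \(\beta\) if \(0<\beta<\beta_{*}\), and none if \(\beta\geq\beta_{*}\). The proof rests on a comparison principle in the hodograph plane, which orders the waves by both amplitude and depth.
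\end{abstract}

\section{Introduction}
\label{sec:introduction}
Two-dimensional irrotational gravity waves of permanent form are described, in a frame moving with the wave, by
\begin{equation}
  \label{eq:euler}
  \begin{aligned}
    &\Delta\psi=0 &&\text{for } -d<y<\eta(x),\\
    &\psi=0,\quad |\nabla\psi|^{2}+2gy=\text{const} &&\text{for } y=\eta(x),\\
    &\psi=-h &&\text{for } y=-d.
  \end{aligned}
\end{equation}
Here \(\psi\) is the stream function, \(\eta\) the free surface and \(h\) the flux. In deep water \(d=h=\infty\), and the last condition becomes \(\nabla\psi\to(0,c)\) as \(y\to-\infty\). We consider smooth solutions that are even in \(x\) and have \(\psi_{y}>0\) up to the boundary. A \emph{Stokes wave} has period \(\lambda\), and \(\eta\) is strictly decreasing on \([0,\lambda/2]\). A \emph{solitary wave} has \(\lambda=\infty\) and \(d<\infty\), decreases strictly for \(x>0\), and tends to a uniform flow at infinity. We take \(\inf\eta=0\), so that \(H=\eta(0)\) is the height and \(d\) is the depth under the trough.

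Let \(a\) be the increase of the velocity potential from crest to trough. The \emph{relative depth} and the \emph{maximal inclination},
\begin{equation*}
  \delta=\frac{h}{a}\in[0,\infty],\qquad \beta=\max_{x}\arctan|\eta'(x)|,
\end{equation*}
are invariant under scaling. Deep water corresponds to \(\delta=\infty\) and solitary waves to \(\delta=0\).

The first waves of large amplitude were constructed by Krasovskii in 1961 \cite{Kr}. He obtained Stokes waves with any prescribed \(\beta<30^{\circ}\) and conjectured that this range is optimal. Keady and Norbury \cite{KN} and Amick and Toland \cite{AT1,AT2} found connected branches of periodic and solitary waves. These lead to highest waves with a stagnation point at the crest \cite{To1,AT1}. Stokes' conjecture that such a crest is a corner of \(120^{\circ}\) was proved by Amick, Fraenkel and Toland \cite{AFT} and by Plotnikov \cite{Pl}, and Plotnikov and Toland constructed a convex highest wave in deep water \cite{PT}. See \cite{To2,survey} for surveys.

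The corresponding questions have been studied intensively for model equations. Ehrnstr\"om and Wahl\'en obtained a highest cusped wave for the Whitham equation \cite{EW}, and Enciso, G\'omez-Serrano and Vergara a convex one \cite{EGV}. Dahne and G\'omez-Serrano constructed a highest wave for the Burgers-Hilbert equation \cite{DG}. The last two works are computer assisted and describe one wave at a time. Here we return to the Euler equations and ask how the whole family of smooth waves is arranged below the highest one.

Although the highest wave is inclined at \(30^{\circ}\) at its crest, Krasovskii's conjecture is false. Longuet-Higgins and Fox \cite{LF1} computed the flow near the rounded crest of an almost-highest wave and found inclinations of about \(30.37^{\circ}\). McLeod \cite{Mc} proved that \(30^{\circ}\) is indeed exceeded, and Amick \cite{Am} proved the upper bound \(31.15^{\circ}\). Amick's bound is an ingredient in the recent estimate of the Froude number by Lokharu and Weber \cite{LW}. For waves with vorticity see Strauss and Wheeler \cite{SW}.

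These results leave open what the optimal bound is, whether it depends on the depth, and how many waves have a given slope. The answer is expressed through the equation for the inclination of the almost-highest wave \cite{LF1,Mc},
\begin{equation}
  \label{eq:inner}
  \theta(\phi)=\frac{1}{\pi}\int_{0}^{\infty}\log\left|\frac{\phi+s}{\phi-s}\right|
  \frac{\sin\theta(s)}{1+3\int_{0}^{s}\sin\theta}\ ds,\qquad \phi>0,
\end{equation}
which contains no parameter. Our main result is the following:

\begin{theorem}
  \label{thm:main}
  Equation \eqref{eq:inner} has exactly one continuous solution \(\theta_{*}:(0,\infty)\to(0,\pi/2]\). Let \(\beta_{*}=\sup\theta_{*}\).
  \begin{enumerate}
  \item Every Stokes wave, of any depth, and every solitary wave has \(\beta<\beta_{*}\).
  \item For every \(\delta\in[0,\infty]\) and every \(\beta\in(0,\beta_{*})\) there is, up to scaling, exactly one wave with relative depth \(\delta\) and maximal inclination \(\beta\).
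  \end{enumerate}
\end{theorem}

\begin{remark}
  By \cite{Mc,Am} we have \(30^{\circ}<\beta_{*}\leq31.15^{\circ}\). Numerical computations give \(\beta_{*}\approx30.3787^{\circ}\) \cite{CG,DHS}. We neither use nor prove these digits. Waves with several different crests per period are not covered by the theorem.
\end{remark}

Theorem \ref{thm:main} is a consequence of a pointwise comparison between any two waves.

\begin{theorem}
  \label{thm:comparison}
  Consider two different Stokes or solitary waves, both scaled so that \(g=1\) and the fluid speed at the crest is \(1\). Suppose that \(a\leq\tilde{a}\) and \(h\leq\tilde{h}\). Then the second wave has strictly larger curvature at the crest. Moreover \(H\leq\tilde{H}\), and at every level \(y\in(0,H)\) below the respective crests the second surface is strictly steeper than the first.
\end{theorem}

Thus \(\beta\) increases strictly along every branch. The speed and the energy, in contrast, are seen numerically to oscillate as the highest wave is approached \cite{LF2}, and \cite[Section 2]{survey} reports numerical indications of the same behaviour for \(\beta\). We also obtain optimal comparisons for three other classical quantities.

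\begin{corollary}
  \label{cor:limits}
  \begin{enumerate}
  \item The downward acceleration of the fluid at the crest is less than \(\theta_{*}'(0)\,g\), and this constant is optimal for every \(\delta\).
  \item For every Stokes wave of finite depth there is a deep-water wave with larger \(H/\lambda\), and a solitary wave with larger \(H/d\).
  \end{enumerate}
\end{corollary}

The numerical value of \(\theta_{*}'(0)\) is \(0.388\) \cite{LF1}. The second statement says that the limiting steepness of deep-water waves and the limiting height of solitary waves bound all Stokes waves.

Let us describe the proof. We use as independent variables the logarithm \(\tau\) of the fluid speed and the flow angle \(\theta\). In this plane the surface is a graph \(\theta=\Theta(\tau)\), and Bernoulli's law says that the potential \(\phi\) satisfies
\begin{equation*}
  \sin\theta\ d\phi=e^{3\tau}\ d\tau
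\end{equation*}
along it. The right hand side is the same for all waves. When the difference of two stream functions is tested against the harmonic function \(e^{\tau}\sin\theta\), the contributions of the two free boundaries therefore cancel exactly. Together with the sign of the velocity difference under the crest, this shows that two ordered graphs cannot touch. A continuation from waves of small amplitude then orders all waves.

The hodograph plane is a classical tool, and weights adapted to a free boundary in it appear in the work of Brezis and Stampacchia on flows past obstacles \cite{BS}. Section \ref{sec:rectangles} adapts the uniqueness argument for sublinear elliptic equations of Brezis and Oswald \cite{BO}. Continuation of a geometric property along a branch is also the strategy of \cite{PT}. Our argument shows along the way that a wave is determined by \(a\) and \(h\), which we need in order to reach waves not assumed to lie on a branch. For deep water and a bounded range of \(a\) this was verified with computer assistance by Kobayashi \cite{Ko}.

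Section \ref{sec:hodograph} sets up the hodograph plane and the order. Section \ref{sec:rectangles} relates the order to the parameters \(a\) and \(h\), and Section \ref{sec:strong} shows that ordered waves cannot touch. The continuation is carried out in Section \ref{sec:continuation}, and Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. Appendix \ref{sec:infinity} contains some elementary estimates.

\section{Reduction to the hodograph plane}
\label{sec:hodograph}
From now on \(g=1\) and the speed at the crest is \(1\). The complex potential \(\zeta=\phi+i\psi\), with \(\zeta=0\) at the crest, maps the fluid between crest and trough conformally onto
\begin{equation*}
  R=R_{a,h}=\{0<\phi<a,\ -h<\psi<0\}.
\end{equation*}
We call the side \(\psi=0\) the \emph{top} and the other sides the \emph{walls}. These are the crest wall \(\phi=0\), the bed \(\psi=-h\) if \(h<\infty\), and the trough wall \(\phi=a\) if \(a<\infty\).

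With \(z=x+iy\), define \(f=\tau+i\theta\) by \(d\zeta/dz=\psi_{y}+i\psi_{x}=e^{f}\). The function \(\psi_{x}\) vanishes on the walls and is nonnegative on the top, so \(0<\theta<\pi/2\) in \(R\). On the surface we have
\begin{equation}
  \label{eq:physical}
  \tan\theta=-\eta',\qquad e^{2\tau}=1+2(H-\eta).
\end{equation}
Since \(y_{\phi}=-e^{-\tau}\sin\theta\), differentiating the second identity gives
\begin{equation}
  \label{eq:bc}
  \theta_{\psi}=\tau_{\phi}=e^{-3\tau}\sin\theta\quad\text{on the top}.
\end{equation}
This is Levi-Civita's formulation. We adopt it as a definition, allowing also \(a=h=\infty\).

\begin{definition}
  Let \(a,h\in(0,\infty]\). A wave on \(R=R_{a,h}\) is a function \(f=\tau+i\theta\), holomorphic in \(R\) and continuous on \(\overline{R}\subset\mathbb{C}\), such that \(0<\theta<\pi/2\) in \(R\), \(\theta=0\) on the walls, and
  \begin{equation}
    \label{eq:integrated}
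    e^{3\tau(\phi,0)}=1+3\int_{0}^{\phi}\sin\theta(s,0)\ ds.
  \end{equation}
\end{definition}

A wave extends holomorphically across the walls by reflection, and across the closed top by Lewy's theorem \cite{Le}. The Neumann datum in \eqref{eq:bc} is bounded by \(1\). Local elliptic estimates and bootstrapping therefore give
\begin{equation}
  \label{eq:bounds}
  |f^{(k)}|\leq C_{k}\quad\text{in }\overline{R},\qquad k\geq1,
\end{equation}
with constants depending only on a lower bound for \(h\). The next lemma, proved in Appendix \ref{sec:infinity}, shows in particular that they are universal.

\begin{lemma}
  \label{lemma:infinity}
  Let \(f\) be a wave on \(R_{a,h}\).
  \begin{enumerate}
  \item We have \(a>\pi\) and \(h>1\).
  \item If exactly one of \(a\), \(h\) is infinite, then \(f\) has a finite real limit as \(\zeta\to\infty\).
  \item If \(a=h=\infty\), then \(\tau\to\infty\) as \(\zeta\to\infty\), \(|\nabla\theta|\leq C/|\zeta|\), and \(\inf_{\phi\geq1}\theta(\phi,0)>0\).
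  \end{enumerate}
  Moreover, \(f\mapsto\theta(\cdot,0)\) is a bijection from the waves on the quadrant \(R_{\infty,\infty}\) to the continuous solutions of \eqref{eq:inner} with values in \((0,\pi/2]\).
\end{lemma}

If \(R\) is not the quadrant and \(\theta<\pi/2\) on the top, then \(z=\int e^{-f}\,d\zeta\) recovers a Stokes or solitary wave.

By Hopf's lemma and \eqref{eq:bc}, \(\theta>0\) on the open top. Hence \(\tau(\phi,0)\) increases strictly from \(0\) to a value \(\ell\leq\infty\), which is infinite only for the quadrant. Define \(\Theta\) by
\begin{equation*}
  \Theta(\tau(\phi,0))=\theta(\phi,0),\qquad \Theta=0\ \text{ on }[\ell,\infty).
\end{equation*}
This function is continuous on \([0,\infty)\) and analytic on \((0,\ell)\). We write \(\kappa=\theta_{\phi}(0,0)=-\tau_{\psi}(0,0)\) for the curvature at the crest.

\begin{lemma}
  \label{lemma:hodograph}
  We have \(\kappa>0\), and \(\Theta(\tau)^{2}/\tau\to2\kappa\) as \(\tau\to0\). The function \(f\) maps \(R\) conformally onto
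  \begin{equation*}
    \Omega=\{0<\tau<\ell,\ 0<\theta<\Theta(\tau)\},
  \end{equation*}
  and extends to a homeomorphism of the closures in the Riemann sphere. There are \(0<\tau_{1}\leq\tau_{2}\leq\ell\) such that the crest wall, the bed and the trough wall correspond to the intervals \([0,\tau_{1}]\), \([\tau_{1},\tau_{2}]\) and \([\tau_{2},\ell]\) of the axis \(\theta=0\). Here \(\tau_{1}=\tau_{2}\) if \(h=\infty\), and \(\tau_{2}=\ell\) if \(a=\infty\).
\end{lemma}
\begin{proof}
  Near the origin \(f=C(i\zeta)^{n}+\dots\) with \(C\) real and nonzero. Positivity of \(\theta\) in \(R\) forces \(C>0\) and \(n\leq2\), and \(n=2\) would make \(\tau\) negative on the top. So \(\kappa=C>0\). On the top, \(\theta\sim\kappa\phi\) and \(\tau\sim\kappa\phi^{2}/2\) by \eqref{eq:bc}.

  By Hopf's lemma and the Cauchy-Riemann equations, \(\tau\) increases strictly as we go down the crest wall, along the bed and up the trough wall. By Lemma \ref{lemma:infinity}, \(e^{-f}\) is continuous on the closure of \(R\) in the sphere. It is injective on the boundary, and the argument principle gives the remaining claims.
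\end{proof}

We now regard \(\zeta=\phi+i\psi\) also as a function on \(\Omega\), and put \(u=-\psi\). This is a positive harmonic function which vanishes on the graph of \(\Theta\). Along the axis,
\begin{equation}
  \label{eq:unimodal}
  u\text{ is nondecreasing on }[0,\tau_{2}]\text{ and nonincreasing on }[\tau_{1},\ell],
\end{equation}
with \(u=+\infty\) at \(\tau_{1}=\tau_{2}\) in deep water. On the graph, \eqref{eq:bc} gives
\begin{equation}
  \label{eq:A}
  \zeta(\tau+i\Theta(\tau))=A(\tau):=\int_{0}^{\tau}\frac{e^{3s}}{\sin\Theta(s)}\ ds,
\end{equation}
and \(|\nabla u|\) times arclength equals \(dA\). Quantities belonging to a second wave \(\tilde{f}\) carry a tilde.

\begin{definition}
  We write \(f\preceq\tilde{f}\) if \(\Theta\leq\tilde{\Theta}\). We write \(f\prec\tilde{f}\) if in addition \(\kappa<\tilde{\kappa}\), \(\Theta<\tilde{\Theta}\) on \((0,\ell)\) and, in case \(a<\infty\), \(\ell<\tilde{\ell}\).
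\end{definition}

If \(f\preceq\tilde{f}\), then \(\ell\leq\tilde{\ell}\), and \(\tilde{A}\leq A\) on \([0,\ell)\). Since \(A\) is the inverse of \(\phi\mapsto\tau(\phi,0)\), we get
\begin{equation}
  \label{eq:tau-order}
  \tau(\phi,0)\leq\tilde{\tau}(\phi,0)\qquad\text{for }0\leq\phi<\min(a,\tilde{a}).
\end{equation}

\begin{lemma}
  \label{lemma:compact}
  Let \(f_{n}\) be waves on \(R_{a_{n},h_{n}}\) with \(\inf\kappa_{n}>0\) and \(a_{n}\to\infty\). Suppose that \(h_{n}=h\) for all \(n\), or that \(h_{n}\to h=\infty\). Then a subsequence converges locally uniformly, with all derivatives, to a wave \(f\) on \(R_{\infty,h}\). If \(f_{n}\preceq\tilde{f}\) for all \(n\), then \(f\preceq\tilde{f}\).
\end{lemma}
\begin{proof}
  A limit exists by \eqref{eq:bounds}, and it satisfies the boundary conditions. It has \(\kappa>0\), so \(0<\theta<\pi/2\) in the interior by the strong maximum principle. The inequality \(\theta_{n}\leq\tilde{\Theta}(\tau_{n})\) on the top passes to the limit.
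\end{proof}

We use the following existence theorem. In the references it is stated for Nekrasov's equation, whose parameter is a constant multiple of \(a\) for periodic waves and of \(h\) for solitary waves.

\begin{theorem}[\cite{KN,AT1,AT2}]
  \label{thm:branches}
  \begin{enumerate}
  \item Let \(0<\delta\leq\infty\) and \(a_{\delta}=\pi\coth(\pi\delta)\). Identify a wave on \(R_{a,\delta a}\), \(a<\infty\), with the point \((a,\theta(a\,\cdot,0))\) of \(\mathbb{R}\times C([0,1])\). There is a connected set \(\mathcal{C}_{\delta}\), consisting of such waves and of the trivial point \((a_{\delta},0)\), on which \(a\) is unbounded.
  \item Identify a wave on \(R_{\infty,h}\), \(h<\infty\), with the point \((h,\theta(h\,\cdot,0))\) of \(\mathbb{R}\times C_{b}([0,\infty))\). There is a connected set \(\mathcal{C}_{0}\), consisting of such waves and of the trivial point \((1,0)\), on which \(h\) is unbounded.
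  \end{enumerate}
\end{theorem}

In particular there is a wave on \(R_{a,h}\) whenever \(\pi\coth(\pi h/a)<a<\infty\), and on \(R_{\infty,h}\) whenever \(1<h<\infty\).

\section{Ordered waves and their rectangles}
\label{sec:rectangles}
In this section we show that a steeper wave cannot live on a smaller rectangle.

\begin{proposition}
  \label{prop:rectangles}
  If \(f\preceq\tilde{f}\) and \(\tilde{R}\subseteq R\), then \(\tilde{R}=R\) and \(\tilde{f}=f\).
\end{proposition}
\begin{proof}
  Let \(r=\tilde{\theta}-\theta\) on \(\tilde{R}\), so that \(r\leq0\) on the walls of \(\tilde{R}\). On the top, write \eqref{eq:bc} as \(\theta_{\psi}=b\theta\) with \(b=e^{-3\tau}\sin\theta/\theta\). By \eqref{eq:tau-order},
  \begin{equation}
    \label{eq:b}
    b-\tilde{b}\geq e^{-3\tau}\left(\frac{\sin\theta}{\theta}-\frac{\sin\tilde{\theta}}{\tilde{\theta}}\right)>0\qquad\text{where }r>0.
  \end{equation}

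  Fix a smooth \(\chi:[0,\infty)\to[0,1]\) which is \(1\) on \([0,1]\) and \(0\) on \([2,\infty)\), and let \(\chi_{t}=\chi(|\zeta|/t)\). Let \(j\) be smooth and convex, with \(j=0\) on \((-\infty,\epsilon]\) and \(j'=1\) on \([2\epsilon,\infty)\). Then \(j(r)\) is subharmonic and vanishes near the walls, and \(\partial_{\psi}\chi_{t}=0\) on the top. Green's formula for \(j(r)\) and \(\chi_{t}\theta\) gives
  \begin{equation*}
    \int_{\text{top}}\chi_{t}\left(j(r)\theta_{\psi}-\theta j'(r)r_{\psi}\right)d\phi\leq\iint_{\tilde{R}}j(r)\,\Delta(\chi_{t}\theta).
  \end{equation*}
  Letting \(\epsilon\to0\) and using \(r\theta_{\psi}-\theta r_{\psi}=\theta\tilde{\theta}(b-\tilde{b})\), we obtain
  \begin{equation}
    \label{eq:green}
    \int_{\text{top}\,\cap\,\{r>0\}}\chi_{t}\,\theta\tilde{\theta}\,(b-\tilde{b})\ d\phi
    \leq\iint_{\tilde{R}}r_{+}\left(2\nabla\chi_{t}\cdot\nabla\theta+\theta\Delta\chi_{t}\right).
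  \end{equation}

  We claim that the right hand side tends to zero as \(t\to\infty\). This is clear if \(\tilde{R}\) is bounded. If \(\tilde{R}\) is a half-strip, the bracket is \(\mathcal{O}(1/t)\) and is supported on a set of area \(\mathcal{O}(t)\), while \(r_{+}\leq\tilde{\theta}\to0\) at infinity.

  If \(\tilde{R}\) is the quadrant, then so is \(R\). By Lemma \ref{lemma:infinity} the right hand side is then at most
  \begin{equation}
    \label{eq:annulus}
    C\iint_{t<|\zeta|<2t}\frac{r_{+}}{|\zeta|^{2}}.
  \end{equation}
  This is bounded in \(t\), so the left hand side of \eqref{eq:green} is bounded too. For \(\phi\geq1\) the function \(\theta\) is bounded below and \(e^{3\tau}\leq4\phi\). Hence \eqref{eq:b} yields \(\int_{1}^{\infty}r_{+}(\phi,0)\,d\phi/\phi<\infty\). Also \(r=\mathcal{O}(\phi)\) near \(\phi=0\). In the variable \(\log(i\zeta)\) the quadrant is a strip, on which \(r_{+}\) is bounded and subharmonic, zero on one side and integrable on the other. By Poisson's formula \(r_{+}\) is integrable over the strip. Thus \eqref{eq:annulus} tends to zero, and the claim follows.

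  From \eqref{eq:b} and \eqref{eq:green} we conclude that \(\tilde{\theta}\leq\theta\) on the top of \(\tilde{R}\). Then \(\tilde{\tau}\leq\tau\) there by \eqref{eq:integrated}, and equality holds by \eqref{eq:tau-order}. Equation \eqref{eq:bc} now gives \(\tilde{\theta}=\theta\) on the top, so \(\tilde{f}=f\) on \(\tilde{R}\). Since \(\theta>0\) in \(R\), no wall of \(\tilde{R}\) meets \(R\). Hence \(\tilde{R}=R\).
\end{proof}

\section{The strong comparison principle}
\label{sec:strong}
This section is devoted to the main step, which is that ordered waves cannot touch.

\begin{proposition}
  \label{prop:strong}
  Let \(f\neq\tilde{f}\) be waves with \(f\preceq\tilde{f}\) and \(R\subseteq\tilde{R}\). Suppose that \(a<\infty\) or \(\tilde{h}<\infty\). Then \(f\prec\tilde{f}\).
\end{proposition}

We keep these assumptions throughout the section. The function \(\tilde{\tau}-\tau\) is bounded and nonnegative on the top of \(R\). It does not vanish identically there, since otherwise \(f=\tilde{f}\), as at the end of the previous proof. In particular \(\Theta\not\equiv\tilde{\Theta}\) on \((0,\ell)\). If \(a<\infty\), then \(\ell=\tilde{\ell}\) would give \(\tilde{a}=\tilde{A}(\ell)<A(\ell)=a\). Therefore
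\begin{equation}
  \label{eq:ell}
  \ell<\tilde{\ell}\quad\text{if }a<\infty.
\end{equation}

On \(\Omega\subseteq\tilde{\Omega}\) we consider the holomorphic function \(V\) and its imaginary part \(w\),
\begin{equation*}
  V=\tilde{\zeta}-\zeta,\qquad w=\imag V=u-\tilde{u}.
\end{equation*}
Note that \(w\leq0\) on the graph of \(\Theta\). We first show that \(w\) has the opposite sign under the crest.

\begin{lemma}
  \label{lemma:crest}
  We have \(\kappa<\tilde{\kappa}\) and \(\tau_{1}<\tilde{\tau}_{1}\), and \(w>0\) on the interval \((0,\tau_{1}]\) of the axis.
\end{lemma}
\begin{proof}
  We work in \(R\). Let \(p\) be the bounded harmonic function which equals \(\tilde{\tau}-\tau\) on the top and has zero normal derivative on the walls. Its boundary values are Lipschitz after even reflection. Hence \(p=\real F_{1}\) for a bounded holomorphic function \(F_{1}\) which is continuous on \(\overline{R}\) and real on the walls.

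  By reflection and the strong maximum principle, \(p>0\) everywhere below the top, including the walls. If \(h=\infty\), then \(p\) tends to its positive mean value as \(\psi\to-\infty\). Since \(p(0)=0\), Hopf's lemma gives \(p(0,\psi)\geq c|\psi|\) for small \(\psi<0\).

  Let \(F_{2}=\tilde{f}-f-F_{1}\). Its real part vanishes on the top, so \(\imag F_{2}\) extends evenly across the top as a bounded harmonic function. On the walls \(\imag F_{2}=\tilde{\theta}\geq0\), with equality on the crest wall. Hence \(\imag F_{2}\geq0\) in \(R\), and on the crest wall
  \begin{equation*}
    \partial_{\psi}\real F_{2}=-\partial_{\phi}\imag F_{2}\leq0.
  \end{equation*}
  Thus \(\real F_{2}\geq0\) there, which means that
  \begin{equation*}
    \tilde{\tau}(0,\psi)-\tau(0,\psi)\geq p(0,\psi)>0\qquad\text{for }-h<\psi<0.
  \end{equation*}
  Letting \(\psi\to0\) gives \(\kappa<\tilde{\kappa}\), and letting \(\psi\to-h\) gives \(\tau_{1}<\tilde{\tau}_{1}\). At the point \(\tau(0,\psi)\) of the axis we have \(u=|\psi|\). The function \(\tilde{u}\) is increasing on \([0,\tilde{\tau}_{1}]\) and reaches the value \(|\psi|\) only at \(\tilde{\tau}(0,\psi)\). So \(w>0\) at that point. The same holds at \(\tau_{1}\), where \(w=+\infty\) if \(h=\infty\).
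\end{proof}

By Lemmas \ref{lemma:hodograph} and \ref{lemma:crest}, \(\Theta<\tilde{\Theta}\) for small \(\tau>0\). Suppose that Proposition \ref{prop:strong} fails. In view of \eqref{eq:ell} there is then a first point \(\tau_{0}\in(0,\ell)\) with \(\Theta(\tau_{0})=\tilde{\Theta}(\tau_{0})\). Let \(P=\tau_{0}+i\Theta(\tau_{0})\).

\begin{lemma}
  \label{lemma:arc}
  There are \(\sigma\in(\tau_{1},\ell)\) and a simple arc \(\Gamma\), joining \(P\) through \(\Omega\) to the point \(\sigma\) of the axis, such that \(w>0\) on \(\Gamma\setminus\{P\}\) and on the interval \((0,\sigma]\) of the axis.
\end{lemma}
\begin{proof}
  The function \(V\) is holomorphic near \(P\). At \(\tau_{0}\) we have \(\Theta=\tilde{\Theta}\) and \(\Theta'=\tilde{\Theta}'\), hence also \(A'=\tilde{A}'\). Differentiating \eqref{eq:A} gives \(\zeta'=A'/(1+i\Theta')\) on the graph. Therefore
  \begin{equation*}
    V(P)=\tilde{A}(\tau_{0})-A(\tau_{0})<0,\qquad V'(P)=0.
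  \end{equation*}
  Since \(V(0)=0\), the function \(V\) is not constant, so \(V-V(P)\) has a zero of finite order at least two. Hence there is a segment going from \(P\) into \(\Omega\) on which, away from \(P\), we have \(w>0\) and \(\real V<0\).

  Let \(E\) be the component of \(\Omega\cap\{w>0,\ \real V<0\}\) that contains this segment. The function \(J=-w\real V=-\frac{1}{2}\imag V^{2}\) is harmonic and positive in \(E\), and it vanishes on \(\Omega\cap\partial E\). Extend it by zero outside \(E\) and regard it as a function on \(R\). It is subharmonic, tends to zero at the top, and satisfies \(0\leq J\leq\phi|\psi|\). As \(R\) is a rectangle or a half-strip, the Phragm\'en-Lindel\"of principle shows that \(J\) cannot tend to zero at every point of the walls.

  Hence there is a point \(\sigma\) of the axis which lies in \(\overline{E}\), corresponds to a finite point of the walls, and satisfies
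  \begin{equation*}
    w(\sigma)>0,\qquad \tilde{\phi}(\sigma)<\phi(\sigma).
  \end{equation*}
  (The set \(E\) cannot accumulate at a point where \(\tilde{u}=+\infty\) and \(u\) is finite, so \(V\) is continuous at \(\sigma\).) The part of \(\Omega\) in a small disc around \(\sigma\) lies in \(E\). We can therefore continue the segment to an arc \(\Gamma\) as required.

  The first inequality gives \(\sigma<\ell\). The second gives \(\phi(\sigma)>0\), so \(\sigma>\tau_{1}\). It also gives \(\tilde{\phi}(\sigma)<a\leq\tilde{a}\), so \(\sigma<\tilde{\tau}_{2}\). By \eqref{eq:unimodal}, \(u\) is nonincreasing and \(\tilde{u}\) is nondecreasing on \([\tau_{1},\sigma]\). Thus \(w\geq w(\sigma)>0\) on that interval. Lemma \ref{lemma:crest} covers \((0,\tau_{1}]\).
\end{proof}

We now use Bernoulli's law to show that such an arc cannot exist.

\begin{proof}[Proof of Proposition \ref{prop:strong}]
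  Let \(\gamma\) and \(\tilde{\gamma}\) be the graphs of \(\Theta\) and \(\tilde{\Theta}\) over \((0,\tau_{0})\). They are disjoint and have the same endpoints, \(0\) and \(P\). Let \(\Sigma\) be the closed region between them. Let \(G\subset\Omega\) be the Jordan domain bounded by \(\gamma\), \(\Gamma\) and the interval \([0,\sigma]\) of the axis. Define \(\rho\) on the plane by
  \begin{equation*}
    \rho=\max(-w,0)\ \text{ in }G,\qquad \rho=\tilde{u}\ \text{ in }\Sigma,\qquad \rho=0\ \text{ elsewhere}.
  \end{equation*}
  By Lemma \ref{lemma:arc}, \(\rho\) vanishes near \(\Gamma\setminus\{P\}\) and near \((0,\sigma]\). It vanishes on \(\tilde{\gamma}\), and it is continuous and positive across \(\gamma\). The functions \(u\) and \(\tilde{u}\) are smooth up to the closures of \(\gamma\) and \(\tilde{\gamma}\). Hence \(\rho\) is Lipschitz with compact support.

  Near \(\tilde{\gamma}\), the function \(\rho\) equals \(\tilde{u}\) extended by zero. Near \(\gamma\), it equals \(\tilde{u}\) minus the extension of \(u\) by zero. In \(G\) it is subharmonic. Therefore, in the sense of distributions,
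  \begin{equation*}
    \Delta\rho=d\tilde{A}\big|_{\tilde{\gamma}}-dA\big|_{\gamma}+\mu\qquad\text{in }\mathbb{C}\setminus\{0,P\},
  \end{equation*}
  where \(\mu\) is a nonnegative measure on \(G\).

  We test this against the harmonic function \(\omega=e^{\tau}\sin\theta\), cut off in discs of radius \(\epsilon\) around \(0\) and \(P\). Since \(\rho\) is Lipschitz, the left hand side gives
  \begin{equation*}
    -\iint\nabla\rho\cdot\nabla\omega+\mathcal{O}(\epsilon)=\mathcal{O}(\epsilon).
  \end{equation*}
  On the right hand side, \eqref{eq:A} gives
  \begin{equation*}
    \int_{\tilde{\gamma}}\omega\ d\tilde{A}=\int_{0}^{\tau_{0}}e^{4\tau}\ d\tau=\int_{\gamma}\omega\ dA.
  \end{equation*}
  Letting \(\epsilon\to0\) we find \(\int_{G}\omega\,d\mu=0\). Since \(\omega>0\) in \(G\), it follows that \(\mu=0\), so \(\rho\) is harmonic in \(G\). But \(\rho\) vanishes near \(\Gamma\setminus\{P\}\) and is positive near \(\gamma\). This is a contradiction.
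\end{proof}

\section{Continuation along the branches}
\label{sec:continuation}
We now remove the assumption that the waves are ordered to begin with. For \(0<\delta\leq\infty\) and a wave \(\tilde{f}\), let \(\mathcal{S}_{\delta}(\tilde{f})\) consist of the trivial point of \(\mathcal{C}_{\delta}\) and of all waves \(f\in\mathcal{C}_{\delta}\) with \(f\preceq\tilde{f}\).

\begin{lemma}
  \label{lemma:open}
  The set \(\mathcal{S}_{\delta}(\tilde{f})\) is closed in \(\mathcal{C}_{\delta}\). The trivial point is an interior point of it, and so is every \(f\in\mathcal{C}_{\delta}\) with \(f\prec\tilde{f}\).
\end{lemma}
\begin{proof}
  By \eqref{eq:integrated}, \eqref{eq:bounds} and interpolation, convergence in \(\mathcal{C}_{\delta}\) implies \(C^{2}\) convergence of \(\tau\) and \(\theta\) on the top, rescaled to \([0,1]\). Closedness follows by passing to the limit in \(\theta\leq\tilde{\Theta}(\tau)\).

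  Let \(Q(\phi)=\theta(\phi,0)^{2}/\tau(\phi,0)\) and \(\tilde{q}(\tau)=\tilde{\Theta}(\tau)^{2}/\tau\). These functions are continuous on \([0,a]\) and \([0,\infty)\) respectively, with \(Q(0)=2\kappa\) and \(\tilde{q}(0)=2\tilde{\kappa}\). The relation \(f\preceq\tilde{f}\) means that
  \begin{equation*}
    Q(\phi)\leq\tilde{q}(\tau(\phi,0))\qquad\text{for }0\leq\phi\leq a.
  \end{equation*}
  If \(f\prec\tilde{f}\), the inequality is strict on all of \([0,a]\). It then persists for nearby waves, because \(\theta/\phi\) and the positive function \(\tau/\phi^{2}\) depend continuously on the wave in the uniform norm.

  For the trivial point, note that \(\theta\leq\frac{\pi}{2}\sin\theta\leq\frac{\pi}{2}e^{3\ell}\tau_{\phi}\) on the top. Integrating \((\theta^{2})_{\phi}=2\theta\theta_{\phi}\) gives
  \begin{equation*}
    Q\leq\pi e^{3\ell}\max_{[0,a]}|\theta_{\phi}(\cdot,0)|.
  \end{equation*}
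  As \(f\) tends to the trivial point, both \(\ell\) and this bound tend to zero, while \(\tilde{q}(0)>0\).
\end{proof}

\begin{lemma}
  \label{lemma:connected}
  Let \(f_{1}\) be a wave on \(R_{1}=R_{a_{1},\delta a_{1}}\) with \(a_{1}<\infty\). Then \(f_{1}\in\mathcal{C}_{\delta}\), the set \(\mathcal{S}=\mathcal{S}_{\delta}(f_{1})\) is connected, and every wave in \(\mathcal{S}\) has \(R\subseteq R_{1}\).
\end{lemma}
\begin{proof}
  Let \(f\in\mathcal{S}\) be a wave different from \(f_{1}\). The rectangles \(R\) and \(R_{1}\) have the same relative depth, so one contains the other. Proposition \ref{prop:rectangles} excludes \(R_{1}\subseteq R\). Hence \(R\subset R_{1}\), and \(f\prec f_{1}\) by Proposition \ref{prop:strong}.

  By Lemma \ref{lemma:open}, \(\mathcal{S}\) is closed and each of its points other than \(f_{1}\) is interior. It is nonempty, and it is not all of \(\mathcal{C}_{\delta}\) because \(a\) is bounded on it. Since \(\mathcal{C}_{\delta}\) is connected, \(f_{1}\in\mathcal{S}\).

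  Finally, let \(\mathcal{S}'\) be a relatively open and closed subset of \(\mathcal{S}\) that does not contain \(f_{1}\). It consists of interior points of \(\mathcal{S}\), so it is open and closed in \(\mathcal{C}_{\delta}\). It is therefore empty, and \(\mathcal{S}\) is connected.
\end{proof}

The next result contains Theorem \ref{thm:comparison}, by \eqref{eq:physical}.

\begin{theorem}
  \label{thm:order}
  If \(f\) and \(\tilde{f}\) are waves with \(R\subseteq\tilde{R}\), then \(f=\tilde{f}\) or \(f\prec\tilde{f}\). There is exactly one wave on the quadrant.
\end{theorem}
\begin{proof}
  Suppose first that \(a<\infty\). Let \(\delta=h/a\) and \(\mathcal{S}=\mathcal{S}_{\delta}(f)\). If \(\tilde{f}\in\mathcal{S}\), then \(\tilde{f}\preceq f\) and \(R\subseteq\tilde{R}\), so \(f=\tilde{f}\) by Proposition \ref{prop:rectangles}.

  Otherwise consider \(\mathcal{S}\cap\mathcal{S}_{\delta}(\tilde{f})\). This set is closed in \(\mathcal{S}\) and contains the trivial point. Each wave in it is different from \(\tilde{f}\) and has its rectangle contained in \(R\subseteq\tilde{R}\). By Proposition \ref{prop:strong} and Lemma \ref{lemma:open}, the set is also open in \(\mathcal{S}\). By Lemma \ref{lemma:connected} it is all of \(\mathcal{S}\) and contains \(f\). Thus \(f\preceq\tilde{f}\), and Proposition \ref{prop:strong} gives \(f\prec\tilde{f}\).

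  Now let \(1<h\leq\infty\). For large \(n\) we have \(\pi\coth(\pi h/n)<n\), so there is a wave \(f_{n}\) on \(R_{n,h}\). By the case just proved, \(\kappa_{n}\) is increasing. Lemma \ref{lemma:compact} gives a wave \(f_{\infty}\) on \(R_{\infty,h}\), and
  \begin{equation*}
    f_{\infty}\preceq\tilde{f}\qquad\text{for every wave }\tilde{f}\text{ with }R_{\infty,h}\subseteq\tilde{R}.
  \end{equation*}
  Taking \(\tilde{R}=R_{\infty,h}\) and using Proposition \ref{prop:rectangles}, we see that \(f_{\infty}\) is the only wave on \(R_{\infty,h}\). For \(h=\infty\) this is the last claim of the theorem.

  It remains to treat \(a=\infty\) and \(h<\tilde{h}\). Here \(h>1\) by Lemma \ref{lemma:infinity}, so \(f=f_{\infty}\preceq\tilde{f}\). If \(\tilde{h}<\infty\), Proposition \ref{prop:strong} gives \(f\prec\tilde{f}\). If \(\tilde{h}=\infty\), let \(\hat{f}\) be the wave on \(R_{\infty,h+1}\). Then \(f\prec\hat{f}\preceq\tilde{f}\).
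\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Let \(f_{*}\) be the unique wave on the quadrant, with graph \(\Theta_{*}\). By Lemma \ref{lemma:infinity}, its inclination \(\theta_{*}\) on the top is the unique solution of \eqref{eq:inner}, and \(\beta_{*}=\sup\Theta_{*}\).

  Let \(f\) be a wave on any other rectangle. Its maximal inclination is attained at some \(\tau\in(0,\ell)\). Theorem \ref{thm:order} gives \(f\prec f_{*}\), so
  \begin{equation*}
    \beta=\Theta(\tau)<\Theta_{*}(\tau)\leq\beta_{*}.
  \end{equation*}
  This proves the first statement. It also shows that \(\theta<\pi/2\) on the top, so that \(f\) defines a Stokes or solitary wave.

  Fix \(\delta\in[0,\infty]\). Any two rectangles of relative depth \(\delta\) are nested. By Theorem \ref{thm:order}, two different waves of relative depth \(\delta\) are therefore strictly ordered, and their maximal inclinations differ.

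  For existence, note that \(\beta\) is continuous on \(\mathcal{C}_{\delta}\) and vanishes at the trivial point. Choose waves \(f_{n}\in\mathcal{C}_{\delta}\) whose rectangles increase to the quadrant. Then \(\kappa_{n}\) is increasing, and by Lemma \ref{lemma:compact} and the uniqueness of \(f_{*}\) we have \(f_{n}\to f_{*}\) locally uniformly with all derivatives. Hence \(\liminf\beta_{n}\geq\theta_{*}(\phi)\) for every \(\phi\), so \(\beta_{n}\to\beta_{*}\). As \(\mathcal{C}_{\delta}\) is connected, \(\beta\) takes every value in \((0,\beta_{*})\) on it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:limits}]
  In our units the downward acceleration at the crest equals \(\kappa\). We have \(\kappa<\kappa_{*}=\theta_{*}'(0)\), and \(\kappa_{n}\to\kappa_{*}\) along the sequence above. This proves the first statement.

  Let \(f\) be a wave on \(R_{a,h}\) with \(a,h<\infty\). Its height is \(H=(e^{2\ell}-1)/2\). Since \(a>\pi\), there is a wave \(\tilde{f}\) on \(R_{a,\infty}\), and \(f\prec\tilde{f}\) gives \(H<\tilde{H}\). The mean \(m\) of \(\tau\) over \(0<\phi<a\) does not depend on \(\psi\), because \(\tau_{\psi}=-\theta_{\phi}\). By \eqref{eq:tau-order}, \(m\leq\tilde{m}\). Jensen's inequality gives
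  \begin{equation*}
    \frac{\lambda}{2}=\int_{0}^{a}e^{-\tau(\phi,-h)}\ d\phi\geq ae^{-m}\geq ae^{-\tilde{m}}=\frac{\tilde{\lambda}}{2},
  \end{equation*}
  where the last equality holds because \(\tilde{f}\to\tilde{m}\) as \(\psi\to-\infty\). Hence \(H/\lambda<\tilde{H}/\tilde{\lambda}\).

  Since \(h>1\), we may instead let \(\tilde{f}\) be the wave on \(R_{\infty,h}\). Again \(\ell<\tilde{\ell}\) and \(H<\tilde{H}\), while
  \begin{equation*}
    d=\int_{-h}^{0}e^{-\tau(a,\psi)}\ d\psi\geq he^{-\ell}>he^{-\tilde{\ell}}=\tilde{d}.
  \end{equation*}
  Hence \(H/d<\tilde{H}/\tilde{d}\).
\end{proof}

\appendix

\section{Elementary estimates and behaviour at infinity}
\label{sec:infinity}

\begin{proof}[Proof of Lemma \ref{lemma:infinity}]
  Recall that \(\tau\geq0\) and \(\theta>0\) on the open top, so \(\theta_{\psi}<\theta\) there.

  \emph{Part 1.} If \(a<\infty\), let \(X(\psi)=\int_{0}^{a}\theta\sin(\pi\phi/a)\,d\phi\). This is a positive multiple of \(\sinh(\pi(\psi+h)/a)\), or of \(e^{\pi\psi/a}\) when \(h=\infty\). Hence \(\frac{\pi}{a}X(0)\leq X'(0)<X(0)\), which gives \(a>\pi\).

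  If \(h<\infty\), let \(Y(\phi)=\int_{-h}^{0}(\psi+h)\theta\,d\psi\). This function is bounded, is positive on \((0,a)\), and vanishes at \(0\) and, if \(a<\infty\), at \(a\). Integration by parts gives
  \begin{equation}
    \label{eq:Y}
    Y''=\theta(\phi,0)-he^{-3\tau(\phi,0)}\sin\theta(\phi,0).
  \end{equation}
  If \(h\leq1\) then \(Y\) is strictly convex, which is impossible.

  \emph{Part 2.} If \(a<\infty=h\), expand the bounded harmonic function \(\theta\) in a sine series in \(\phi\). It follows that \(f\) converges exponentially to a real constant.

  Let \(h<\infty=a\), and suppose that \(\tau(\phi,0)\) is unbounded. By \eqref{eq:Y}, \(Y''\geq\theta(\phi,0)/2\) for large \(\phi\). Since \(Y'\) is bounded, \(\theta(\cdot,0)\) is integrable, which contradicts \eqref{eq:integrated}. So \(\tau(\phi,0)\) has a finite limit and \(\theta(\cdot,0)\) is integrable. By \eqref{eq:bounds} it tends to zero. Poisson's formula shows that \(\theta\to0\) uniformly in \(\psi\), and \(\nabla\theta\to0\) by interpolation. Hence \(f\) has a real limit.

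  \emph{Part 3.} Fix \(\phi_{0}>0\) and let \(k=\frac{2}{\pi}e^{-3\tau(\phi_{0},0)}\). On the top, \(\theta_{\psi}\geq k\theta\) for \(0<\phi<\phi_{0}\). The positive function \(Z(\phi)=\int_{-\infty}^{0}e^{k\psi}\theta\,d\psi\) then satisfies
  \begin{equation*}
    Z''=-(\theta_{\psi}-k\theta)\big|_{\psi=0}-k^{2}Z\leq-k^{2}Z\qquad\text{on }(0,\phi_{0}).
  \end{equation*}
  Sturm's comparison theorem gives \(k\phi_{0}\leq\pi\). Together with \eqref{eq:integrated} this yields
  \begin{equation}
    \label{eq:growth}
    \frac{2\phi}{\pi^{2}}\leq e^{3\tau(\phi,0)}\leq1+3\phi.
  \end{equation}
  In particular \(0\leq\tau_{\phi}\leq C/(1+\phi)\) on the top. After rescaling dyadic annuli to unit size, the local estimates behind \eqref{eq:bounds} give \(|f'|\leq C/|\zeta|\). So \(\tau\) has bounded oscillation on the arcs \(|\zeta|=\text{const}\), and \(\tau\to\infty\) by \eqref{eq:growth}.

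  The function
  \begin{equation*}
    \frac{1}{\pi}\int_{0}^{\infty}\log\left|\frac{s+\zeta}{s-\zeta}\right|\tau_{\phi}(s,0)\ ds
  \end{equation*}
  is bounded and harmonic in the quadrant. It vanishes on the crest wall and has the same Neumann datum as \(\theta\) on the top. By reflection and Liouville's theorem it equals \(\theta\). Thus \(\theta(\cdot,0)\) solves \eqref{eq:inner}.

  By \eqref{eq:growth} there is \(K>1\) such that \(\tau(K\phi,0)-\tau(\phi,0)\geq1\) for all \(\phi\geq1\). Keeping only \(\phi<s<K\phi\) in the integral gives
  \begin{equation*}
    \theta(\phi,0)\geq\frac{1}{\pi}\log\frac{K+1}{K-1}\qquad\text{for }\phi\geq1.
  \end{equation*}

  \emph{The bijection.} A wave is determined by \(\theta(\cdot,0)\), because \eqref{eq:integrated} then gives \(f\) on the top. Conversely, let \(\theta\) solve \eqref{eq:inner} with values in \((0,\pi/2]\), and put \(N(s)=\sin\theta(s)/(1+3\int_{0}^{s}\sin\theta)\). Then \(0<N\leq1\), and \(\int_{1}^{\infty}N(s)\,ds/s<\infty\) because the integral in \eqref{eq:inner} converges. Hence
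  \begin{equation*}
    f(\zeta)=\frac{i}{\pi}\int_{0}^{\infty}\log\left(\frac{s+\zeta}{s-\zeta}\right)N(s)\ ds
  \end{equation*}
  is holomorphic in the quadrant, continuous on its closure and real on the crest wall. On the top, \(\imag f=\theta\) and \(\real f=\int_{0}^{\phi}N\), which is \eqref{eq:integrated}. For each \(s\) the positive kernel \(\log|(s+\zeta)/(s-\zeta)|\) is the Poisson integral of its boundary values. By Tonelli's theorem so is \(\imag f\), and therefore \(0<\imag f<\pi/2\). Thus \(f\) is a wave.
\end{proof}

\end{document}
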